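\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Analytic maximisers of the min-max width of three-spheres are Zoll}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
What is special about a Riemannian three-sphere whose Simon-Smith width cannot be increased by small conformal deformations of the same volume? We prove that, if the metric is real-analytic, then it is Zoll: every tangent plane is tangent to exactly one minimal two-sphere. Nothing is assumed about curvature or about stable minimal surfaces. We also prove that homogeneous metrics near the round one are local maxima in their conformal classes, and that the normalised width has no local maximum among all smooth metrics.
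\end{abstract}

\maketitle

\section{Introduction}

The equators of the round three-sphere are the largest leaves of the most economical sweep-outs of $S^3$ by two-spheres. They are also as numerous as one could wish, since each tangent plane belongs to exactly one of them. This paper is about the reason why the second property accompanies metrics that are extremal for the first.

Call \textit{sweep-out} a family $\Sigma_t=F_t(S^3\cap\{x^4=t\})$, $t\in[-1,1]$, where $F_t$ is a smooth path of diffeomorphisms isotopic to the identity. The \textit{Simon-Smith width} and the \textit{normalised width} of a metric $g$ on $S^3$ are
\[
W(S^3,g)=\inf_{\{\Sigma_t\}}\ \max_{t}\ area(\Sigma_t,g)\qquad\text{and}\qquad \frac{W(S^3,g)}{vol(S^3,g)^{2/3}}.
\]
Ambrozio and Montezuma \cite{AmbMon} began the study of the normalised width as a functional on a conformal class. One of their main questions is what the geometry of a maximising metric can be. We answer it for real-analytic metrics.

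\subsection{Locally maximising metrics}
Proposition 1.4.1 of \cite{AmbMon} states that, if $g$ is a local maximum of the normalised width in its conformal class, then there are embedded minimal two-spheres $\Sigma_i$, of Morse index at most one and area at most $W(S^3,g)$, such that
\begin{equation}\label{eq-equi}
\lim_{k\to\infty}\frac{\sum_{i=1}^k\int_{\Sigma_i}f\,dA}{\sum_{i=1}^k area(\Sigma_i)}=\fint_{S^3}f\,dV\qquad\text{for all } f\in C^0(S^3).
\end{equation}
If $g$ has \textit{property $(\star)$}, meaning that no stable embedded minimal two-sphere has area at most $W(S^3,g)$, the $\Sigma_i$ can be taken of index one and area $W(S^3,g)$.

Condition \eqref{eq-equi} concerns points and says nothing about tangent planes. Small families of minimal surfaces can satisfy it. The slices of $S^2\times S^1$ do so with one parameter, and the Clifford tori made of fibres of a Hopf fibration of the round three-sphere do so with two.

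At the other extreme are the metrics introduced by Ambrozio, Marques and Neves \cite{AmbMarNev1}. A \textit{Zoll family} in $(S^3,g)$ is a smooth family of embedded minimal two-spheres, parametrised by $\mathbb{RP}^3$, such that every tangent two-plane of $S^3$ is tangent to exactly one of its members. If such a family exists, $g$ is called \textit{Zoll}. Our main result is the following.

\begin{thm}\label{thm-main}
Let $g$ be a real-analytic metric on $S^3$ that is a local maximum of the normalised width in its conformal class. Then $g$ is Zoll. The members of the Zoll family are the only immersed minimal two-spheres of $(S^3,g)$, and they have index one, nullity three and area $W(S^3,g)$.
\end{thm}

By \cite{AmbMarNev2}, Theorem B, it follows that all four spherical area widths of $g$ coincide. Maximality enters the proof only through \eqref{eq-equi}, so that Theorem \ref{thm-main} is a consequence of the next statement.

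\begin{thm}\label{thm-equi}
If a real-analytic metric on $S^3$ admits a sequence of embedded minimal two-spheres, of index at most one and bounded area, that satisfies \eqref{eq-equi}, then all the conclusions of Theorem \ref{thm-main} hold.
\end{thm}

The idea is that a family of unstable minimal two-spheres with fewer than three parameters always has an envelope, along which its density is singular. The difficulty is that other spheres, weighted by a measure about which nothing is known, might cancel this singularity. We show that minimal surfaces cannot do so.

\subsection{Upper bounds for the normalised width}
Let $\mathcal{Y}(S^3,[g])$ be the infimum of $vol^{-1/3}\int R\,dV$ over the conformal class of $g$. Under property $(\star)$, the inequality below was proved for local maxima in \cite{AmbMon}, Proposition 5.3.1. For analytic metrics, that property becomes a conclusion.

\begin{cor}\label{cor-yamabe}
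Under the assumptions of Theorem \ref{thm-main},
\[
\mathcal{Y}(S^3,[g])\,W(S^3,g)\leq 24\pi\, vol(S^3,g)^{2/3},
\]
with equality if and only if $g$ has constant sectional curvature. In particular, if the supremum of the normalised width in the conformal class of the round metric is attained by a real-analytic metric, then this metric is round.
\end{cor}

We do not prove that suprema are attained. Whether the round metric is the absolute maximum in its conformal class is not decided here.

\subsection{Smooth metrics}
For smooth metrics we do not obtain a whole Zoll family, but we obtain its infinitesimal version.

\begin{thm}\label{thm-smooth}
Let $g$ be a smooth metric with property $(\star)$ that is a local maximum of the normalised width in its conformal class. Then every point of $S^3$ lies on an embedded minimal two-sphere of area $W(S^3,g)$, index one and nullity three.
\end{thm}

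Three is the largest nullity that such a sphere can have. The same method settles what happens when the conformal class is allowed to vary.

\begin{thm}\label{thm-nomax}
The normalised width has no local maximum in the space of all smooth metrics on $S^3$.
\end{thm}

This is in contrast with the two-sphere, where the round metric is a local maximum of the systolic ratio \cite{AbbBraHrySal}.

\subsection{Homogeneous three-spheres}
The only local maximum exhibited in \cite{AmbMon} is the round metric $g_1$. It is conjectured there that all homogeneous metrics are local maxima in their conformal classes, or at least critical points. Such metrics are analytic and, up to isometry, left-invariant on the group of unit quaternions. We confirm the stronger form of the conjecture near $g_1$.

\begin{thm}\label{thm-homogeneous}
Every non-round left-invariant metric on $S^3$ that is sufficiently close to $g_1$ is a local maximum of the normalised width in its conformal class, in the $C^2$ topology. The maximum is strict up to scaling.
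\end{thm}

\subsection{Related results, and structure of the paper}
Equidistribution entered min-max theory with the work of Marques, Neves and Song \cite{MarNevSon}. Zoll metrics on $S^3$ form an infinite-dimensional class \cite{AmbMarNev1}, and Zoll families have been studied further in \cite{Amb}, \cite{Mar} and \cite{Lan}.

The result closest to Theorem \ref{thm-main} is the characterisation of Zoll metrics by the equality of the four spherical widths \cite{AmbMarNev2}. There, a three-parameter family of minimal spheres is obtained by Lusternik-Schnirelmann theory. Here only the first width is involved, and the three parameters come from Section \ref{Sec-3}. Our last step, from a three-parameter family to a Zoll family, follows ideas of \cite{AmbMarNev2} and \cite{MeeMirPerRos}, and uses the uniqueness theorem of G\'alvez and Mira \cite{GalMir}.

Theorem \ref{thm-main} also has an analogue in contact geometry, where \'Alvarez Paiva and Balacheff \cite{AlvBal} proved that critical points of the systolic ratio are Zoll. In their setting, variations are arbitrary functions on phase space. A conformal variation only sees the base point.

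Section \ref{Sec-2} collects facts about minimal two-spheres. Section \ref{Sec-3} contains the analysis of envelopes and the proof of Theorem \ref{thm-smooth}. Theorem \ref{thm-equi} and Corollary \ref{cor-yamabe} are proved in Section \ref{Sec-4}, Theorem \ref{thm-nomax} in Section \ref{Sec-5}, and Theorem \ref{thm-homogeneous} in Section \ref{Sec-6}. The Appendix contains a compactness theorem for analytic metrics and an elementary inequality.

\section{Minimal two-spheres of index at most one}\label{Sec-2}

We write $\mathcal{M}_\Lambda$ for the set of embedded minimal two-spheres in $(S^3,g)$ of index at most one and area at most $\Lambda$, with the smooth topology. The unit normal and the second fundamental form of a surface are denoted by $N$ and $A$.

\subsection{Jacobi functions}

\begin{lemm}\label{lemm-jacobi}
Let $\Sigma$ be a minimal two-sphere of index one.
\begin{itemize}
\item[$i)$] For every $x\in\Sigma$, the map $J\mapsto (J(x),dJ(x))$ is injective on the space of Jacobi functions. In particular, the nullity is at most three.
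\item[$ii)$] Two linearly independent Jacobi functions have a common zero, at which their differentials are linearly independent.
\end{itemize}
\end{lemm}

\begin{proof}
A non-zero Jacobi function is a second eigenfunction of the Jacobi operator. By Cheng's theorem \cite{Che}, such a function on a two-sphere has no critical point on its zero set. This is $i)$.

If $J_1$ and $J_2$ have no common zero, we can write $J_1+iJ_2=\varrho e^{i\theta}$, with $\varrho>0$ and $\theta$ a real function on $\Sigma$. Then $\dv(\varrho^2\nabla\theta)=J_1\Delta J_2-J_2\Delta J_1=0$. Hence $\theta$ is constant, and $J_1$, $J_2$ are dependent. The assertion about differentials follows from $i)$.
\end{proof}

For $\Sigma\in\mathcal{M}_\Lambda$ put $q(\Sigma)=\int_\Sigma \left(Ric(N,N)+|A|^2\right)dA$. Then $q\leq 0$ if $\Sigma$ is stable, and $q\leq 8\pi$ in any case (\cite{MarNev}, Appendix A). By the Gauss equation and the Gauss-Bonnet theorem,
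\begin{equation}\label{eq-gauss}
\int_\Sigma R\,dA=8\pi+2q(\Sigma)-\int_\Sigma|A|^2dA .
\end{equation}

\subsection{Local families}\label{sub-local}
We recall the Lyapunov-Schmidt reduction (\textit{cf}.\ \cite{Whi}). Let $\Sigma$ be an embedded minimal two-sphere, $K$ its space of Jacobi functions, and $\Pi$ the $L^2$ projection onto $K$. Let $\mathcal{H}(u)$ be the mean curvature of the normal graph of $u$. The map $u\mapsto\mathcal{H}(u)+\Pi u$ is a local diffeomorphism from $C^{2,\alpha}(\Sigma)$ to $C^{0,\alpha}(\Sigma)$ near $0$. For $s$ in a small ball $B\subset K$, let $u(s)$ be the preimage of $s$, and let $\Sigma_s$ be its graph. We call $\{\Sigma_s\}_{s\in B}$ the \textit{local family} of $\Sigma$. It has the following properties.
\begin{itemize}
\item[$a)$] The normal velocity of $\Sigma_s$ at $s=0$, in the direction $J\in K$, is $J$.
\item[$b)$] The mean curvature of $\Sigma_s$ is $\mathcal{R}(s):=s-\Pi u(s)\in K$, and $\mathcal{R}(s)=O(|s|^2)$.
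\item[$c)$] Every minimal sphere close to $\Sigma$ is one of the $\Sigma_s$.
\item[$d)$] If $g$ is analytic, then so are $\Sigma$ and $\mathcal{H}$, and therefore so is $\mathcal{R}$.
\end{itemize}

\subsection{Equidistributed measures}
Let $\mathcal{K}\subset\mathcal{M}_\Lambda$ be compact. A finite Borel measure $\nu$ on $\mathcal{K}$ will be called \textit{equidistributed} if
\begin{equation}\label{eq-measure}
\int_{\mathcal{K}}\left(\int_\Sigma f\,dA\right)d\nu(\Sigma)=\int_{S^3}f\,dV
\end{equation}
for all continuous, and hence for all bounded Borel, functions $f$.

If a sequence in $\mathcal{K}$ satisfies \eqref{eq-equi}, such a measure exists. Indeed, areas are bounded from below on $\mathcal{K}$, so the measures
\[
\frac{vol(S^3,g)}{\sum_{i\leq k}area(\Sigma_i)}\sum_{i\leq k}\delta_{\Sigma_i}
\]
have bounded mass, and any weak limit of them will do.

\section{Envelopes}\label{Sec-3}

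In this section $g$ is smooth, and $\nu$ is an equidistributed measure on a compact set $\mathcal{K}\subset\mathcal{M}_\Lambda$.

\subsection{A one-sided estimate}
The next lemma is what prevents cancellations.

\begin{lemm}\label{lemm-onesided}
Let $d$ and $\chi\geq0$ be smooth functions on $S^3$. Suppose that, at every point of $\Gamma=\{d=0\}$ in the support of $\chi$, we have $\nabla d\neq0$ and $\tr_{T\Gamma}\nabla^2d>0$. Then there is $C$ such that
\[
I_\varepsilon(\Sigma):=\int_\Sigma\chi\,\frac{d}{d^2+\varepsilon^2}\,dA\geq-C\qquad\text{for all }\Sigma\in\mathcal{K}\text{ and }\varepsilon>0 .
\]
\end{lemm}

\begin{proof}
By compactness, it suffices to treat the surfaces $\Sigma'$ near a fixed $\Sigma\in\mathcal{K}$. Writing them as graphs over $\Sigma$, we have
\[
I_\varepsilon(\Sigma')=\int_\Sigma a\,\frac{u}{u^2+\varepsilon^2}\,dA,
\]
where $a\geq 0$ and $u$ depend continuously on $\Sigma'$ in the smooth topology, and $u=d$ when $\Sigma'=\Sigma$. Using a partition of unity, we may assume that $a$ is supported in a small neighbourhood of a point $x\in\Sigma$.

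If $d(x)\neq0$, or if $x$ is not in the support of $\chi$, the integrand is bounded. If $\Sigma$ is transverse to $\Gamma$ at $x$, we use $u$ as one of two coordinates. Since $u/(u^2+\varepsilon^2)$ is odd, the integral is bounded in terms of the $C^1$ norm of the amplitude.

Suppose finally that $\Sigma$ is tangent to $\Gamma$ at $x$. As $\Sigma$ is minimal,
\[
\Delta_\Sigma d\,(x)=\tr_{T_x\Gamma}\nabla^2d>0.
\]
Thus there are coordinates around $x$ in which $\partial_1u(x)=0$ and $\partial_1^2u(x)>0$ for $\Sigma'=\Sigma$. The one-variable Morse lemma with parameters gives coordinates $(\xi,\eta)$, depending continuously on $\Sigma'$, in which $u=\xi^2+b(\eta)$. Now apply Lemma \ref{lemm-elementary} for each $\eta$, and integrate in $\eta$.
\end{proof}

\subsection{Two-parameter families carry no mass}

\begin{prop}\label{prop-envelope}
Let $\{\Sigma_s\}$, with $s$ near $0$ in $\mathbb{R}^2$, be a smooth family of embedded two-spheres, not necessarily minimal. Suppose that its two normal velocities at $s=0$ have a common zero at which their differentials are independent. Then there is a disc $D$ around $0$ such that $\{\Sigma_s;\,s\in D\}\cap\mathcal{K}$ is $\nu$-null.
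\end{prop}

\begin{proof}
Choose coordinates $(y,z)\in\mathbb{R}^2\times\mathbb{R}$, centred at the common zero, in which $\Sigma_s$ is the graph $z=F(y,s)$ and $F(y,0)=0$. By hypothesis, $F_s(0,0)=0$ and the matrix $F_{sy}(0,0)$ is invertible. So, on a small disc $D$, the map $s\mapsto\Sigma_s$ is injective, and there is a smooth map $y(s)$ such that
\begin{equation}\label{eq-focal}
F_s(y(s),s)=0\qquad\text{and}\qquad F_{sy}(y(s),s)\text{ is invertible}.
\end{equation}
Let $Q_s$ be the quadratic form $F_{ss}(y(s),s)$. Define a measure on $D$ by $\sigma(E)=\nu(\{\Sigma_s;\,s\in E\}\cap\mathcal{K})$. We suppose that $\sigma\neq0$ and derive a contradiction.

\smallskip
\textit{Step 1: $\sigma$ has a bounded density.} For $s_0\in D$ and small $\varepsilon$,
\begin{equation}\label{eq-slab}
\sigma\{s;\ |F(y(s_0),s)-F(y(s_0),s_0)|\leq\varepsilon\}\leq C\varepsilon .
\end{equation}
Indeed, the corresponding spheres all have area at least $c\varepsilon^2$ inside one ball of volume $C\varepsilon^3$, and \eqref{eq-measure} applies. By \eqref{eq-focal},
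\begin{equation}\label{eq-taylor}
F(y(s_0),s_0+v)-F(y(s_0),s_0)=\tfrac12Q_{s_0}(v)+O(|v|^3).
\end{equation}
Hence every disc of radius $r$ has $\sigma$-measure at most $Cr^2$. It follows that $d\sigma=\vartheta\,ds$ with $\vartheta$ bounded.

\smallskip
\textit{Step 2: $Q_s$ is definite for $\sigma$-almost every $s$.} Let $s_0$ be a Lebesgue point of $\vartheta$ with $\vartheta(s_0)>0$, and let
\[
E_\delta=\{v\in\mathbb{R}^2;\ |v|\leq1,\ |Q_{s_0}(v)|\leq\delta\}.
\]
By \eqref{eq-slab} and \eqref{eq-taylor}, we have $\sigma(s_0+rE_\delta)\leq C\delta r^2$ for all small $r$. Letting $r\to0$ gives $\vartheta(s_0)|E_\delta|\leq C\delta$. If $Q_{s_0}$ were indefinite or degenerate, then $|E_\delta|\geq c\delta\log(1/\delta)$ for small $\delta$, which is impossible.

\smallskip
\textit{Step 3: the envelope.} Fix $s_0$ in the support of $\sigma$ such that $\Sigma_{s_0}\in\mathcal{K}$ and $Q_{s_0}$ is definite. Replacing $z$ by $-z$ if needed, we assume that $Q_{s_0}>0$. Differentiation of \eqref{eq-focal} shows that $y'(s_0)$ is invertible. Let $s(y)$ be the local inverse of $y(s)$, and define
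\[
d(y,z)=z-F(y,s(y)).
\]
For $y$ near $y(s_0)$, the function $F(y,\cdot)$ has a non-degenerate minimum at $s(y)$. Therefore, for $s$ near $s_0$,
\begin{equation}\label{eq-contact}
c|y-y(s)|^2\leq d\leq C|y-y(s)|^2\qquad\text{on }\Sigma_s,\text{ near }p_0,
\end{equation}
where $p_0$ is the point of $\Sigma_{s_0}$ above $y(s_0)$. In particular, $\Sigma_{s_0}$ touches $\Gamma=\{d=0\}$ at $p_0$. Since it is minimal,
\[
\tr_{T_{p_0}\Gamma}\nabla^2d=\Delta_{\Sigma_{s_0}}d\,(p_0)>0.
\]
Thus Lemma \ref{lemm-onesided} applies to $d$ and to a cut-off function $\chi$ that is positive at $p_0$ and has small support. By \eqref{eq-measure},
\[
\int_{\mathcal{K}}I_\varepsilon\,d\nu=\int_{S^3}\chi\,\frac{d}{d^2+\varepsilon^2}\,dV .
\]
The right-hand side is bounded as $\varepsilon\to0$, because $d$ can be used as a coordinate and the kernel is odd. Since $I_\varepsilon\geq-C$, Fatou's lemma shows that $\liminf_{\varepsilon\to 0} I_\varepsilon<\infty$ almost everywhere with respect to $\nu$.

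On the other hand, \eqref{eq-contact} and monotone convergence give
\[
I_\varepsilon(\Sigma_s)\longrightarrow\int_{\Sigma_s}\frac{\chi}{d}\,dA=+\infty
\]
for every $s$ near $s_0$. This contradicts the choice of $s_0$ in the support of $\sigma$.
\end{proof}

\subsection{Nullity three}

\begin{prop}\label{prop-three}
Let $\Sigma\in\mathcal{K}$ have index one.
\begin{itemize}
\item[$i)$] If its nullity is at most two, then $\Sigma$ has a $\nu$-null neighbourhood.
\item[$ii)$] If its nullity is three, and the ball $B$ of its local family is small enough, then $\{\Sigma_s;\,s\in P\}\cap\mathcal{K}$ is $\nu$-null for every smooth surface $P\subset B$.
\end{itemize}
\end{prop}

\begin{proof}
If the nullity is two, Proposition \ref{prop-envelope} applies to the local family, by Lemma \ref{lemm-jacobi}. If the nullity is one, the Jacobi function has a regular zero. We add a second parameter to the local family, with a velocity that vanishes at this zero and has an independent differential there. Proposition \ref{prop-envelope} applies to the enlarged family. If the nullity is zero, we choose both velocities in this way. In all cases, $i)$ follows from property $c)$ of Subsection \ref{sub-local}.

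In case $ii)$, every orthonormal pair in $K$ has a transverse common zero. Such zeros persist under $C^1$-small perturbations, uniformly over the compact set of pairs. So, if $B$ is small, Proposition \ref{prop-envelope} applies around every point of $P$. Countably many of the resulting discs cover $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
By property $(\star)$ and Theorem \ref{thm-sharp}, the set $\mathcal{K}$ of index one embedded minimal spheres of area $W(S^3,g)$ is compact. It contains a sequence satisfying \eqref{eq-equi}, so it carries an equidistributed measure. By Proposition \ref{prop-three}, this measure is concentrated on the closed subset of spheres of nullity three. The union of these spheres is closed and, by \eqref{eq-measure}, has full volume.
\end{proof}

The next consequence will be used twice.

\begin{cor}\label{cor-geodesic}
If $\nu$-almost every sphere is totally geodesic and has index one, then $g$ has constant sectional curvature.
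\end{cor}

\begin{proof}
Suppose not. By Schur's lemma, there is a non-empty open set $U$ on which $Ric$ has a simple eigenvalue, with a smooth unit eigenvector field $e$. By the Codazzi equation, the normal of a totally geodesic surface is an eigenvector of $Ric$. Inside $U$, it is therefore parallel or orthogonal to $e$.

Let $\Sigma\in\mathcal{K}$ have nullity three and contain a point $x\in U$. Let $\gamma$ be a short geodesic normal to $\Sigma$ at $x$. Assign to $s\in B$ the point $\Sigma_s\cap\gamma$ and the normal of $\Sigma_s$ there. By Lemma \ref{lemm-jacobi}, this is a local diffeomorphism onto the three-manifold of unit vectors along $\gamma$. Hence the totally geodesic $\Sigma_s$ near $\Sigma$ have their parameters in a smooth surface.

By Proposition \ref{prop-three}, almost no sphere meets $U$. This contradicts \eqref{eq-measure}.
\end{proof}

\section{Analytic maximising metrics}\label{Sec-4}

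\subsection{Proof of Theorem \ref{thm-equi}}
Let $\Lambda$ bound the areas of the spheres in the sequence. By Theorem \ref{thm-compact}, the set $\mathcal{M}_\Lambda$ is compact, and so it carries an equidistributed measure $\nu$. Let $\mathcal{Z}\subset\mathcal{M}_\Lambda$ be the set of spheres of index one and nullity three whose local family consists entirely of minimal spheres, that is, for which $\mathcal{R}\equiv0$.

\smallskip
\textit{The measure $\nu$ is concentrated on $\mathcal{Z}$.} There are finitely many stable spheres in $\mathcal{M}_\Lambda$, by Theorem \ref{thm-compact}. Each has zero volume, so it is $\nu$-null by \eqref{eq-measure}. The index one spheres of nullity at most two form a null set by Proposition \ref{prop-three}.

Let $\Sigma$ have nullity three and $\mathcal{R}\not\equiv0$. Some component $\phi$ of $\mathcal{R}$ is a non-zero analytic function on $B$. Its zero set is contained in the union of the countably many smooth surfaces
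\[
\{\partial^\alpha\phi=0,\ d(\partial^\alpha\phi)\neq0\}.
\]
By Proposition \ref{prop-three}, $\Sigma$ has a null neighbourhood. This proves the claim. In particular, $\mathcal{Z}$ is not empty.

\smallskip
\textit{The set $\mathcal{Z}$ is a closed three-manifold.} Let $\Sigma\in\mathcal{Z}$. The nearby spheres $\Sigma_s$ are minimal, have the same area, and have nullity at least three. The first and fifth eigenvalues of their Jacobi operators stay away from zero, so they have index one and nullity three. Each of them has a three-parameter family of minimal neighbours, which fills an open subset of its own local family. Thus $\Sigma_s\in\mathcal{Z}$, and $\mathcal{Z}$ is a three-manifold whose tangent spaces are the spaces of Jacobi functions.

Next, let $\Sigma\in\mathcal{M}_\Lambda$ be a limit of elements of $\mathcal{Z}$. Its second, third and fourth eigenvalues vanish, so it has index one and nullity three. Its map $\mathcal{R}$ vanishes on an open set, hence identically. Thus $\mathcal{Z}$ is closed in $\mathcal{M}_\Lambda$, and therefore compact.

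\smallskip
\textit{The set $\mathcal{Z}$ is a Zoll family.} Let $\mathcal{I}$ be the closed five-manifold of triples $(\Sigma,N,x)$, where $\Sigma\in\mathcal{Z}$, $N$ is a unit normal field of $\Sigma$, and $x\in\Sigma$. Consider the map
\[
ev:(\Sigma,N,x)\in\mathcal{I}\longmapsto (x,N(x))\in US^3
\]
into the unit tangent bundle. A tangent vector to $\mathcal{I}$ is a pair $(J,v)$, with $J$ a Jacobi function and $v\in T_x\Sigma$. It moves the point with velocity $v+J(x)N$, and the normal with velocity $\nabla_vN-\nabla J(x)$. By Lemma \ref{lemm-jacobi}, both velocities vanish only if $v=0$ and $J=0$. So $ev$ is a local diffeomorphism, and hence a covering. Since $US^3\cong S^3\times S^2$ is simply connected, $ev$ maps each component $\mathcal{I}_0$ of $\mathcal{I}$ diffeomorphically onto $US^3$.

We now use the theorem of G\'alvez and Mira (\cite{GalMir}, Theorem 2.4) in the following form. If each unit tangent vector of a three-manifold is the normal of exactly one member of a smooth family of oriented minimal surfaces, then every immersed oriented minimal two-sphere is a member of that family.

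Applied to the oriented spheres in $\mathcal{I}_0$, this shows that they include all immersed minimal two-spheres, with both orientations. Hence $\mathcal{I}=\mathcal{I}_0$, and each two-plane is tangent to exactly one element of $\mathcal{Z}$. The simply connected manifold $\mathcal{I}$ is a sphere bundle over a double cover of $\mathcal{Z}$. So $\pi_1(\mathcal{Z})=\mathbb{Z}_2$, and $\mathcal{Z}\cong\mathbb{RP}^3$ by Perelman's classification of closed three-manifolds with finite fundamental group.

Finally, all minimal two-spheres have index one and the same area, so $g$ has property $(\star)$. Under this property, the width is the area of an embedded minimal two-sphere (\cite{AmbMon}, Lemma 2.1.2). The common area is therefore $W(S^3,g)$. This proves Theorem \ref{thm-equi}, and with it Theorem \ref{thm-main}. \qed

\subsection{On the Yamabe invariant}
We prove Corollary \ref{cor-yamabe}. Taking $f=1$ in \eqref{eq-measure} gives $vol(S^3,g)=W(S^3,g)\,\nu(\mathcal{Z})$. Taking $f=R$, and using \eqref{eq-gauss} together with $q\leq8\pi$, we obtain
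\[
\frac{\mathcal{Y}(S^3,[g])\,W(S^3,g)}{vol(S^3,g)^{2/3}}\leq W(S^3,g)\fint_{S^3}R\,dV\leq24\pi-\fint_{\mathcal{Z}}\left(\int_\Sigma|A|^2dA\right)d\nu .
\]
If equality holds, almost every sphere is totally geodesic, and Corollary \ref{cor-geodesic} applies. Conversely, round metrics give equality, since
\[
\mathcal{Y}(S^3,[g_1])=6(2\pi^2)^{2/3}\qquad\text{and}\qquad W(S^3,g_1)=4\pi.
\]
The last assertion of the corollary follows. \qed

\section{Changing the conformal class}\label{Sec-5}

\subsection{A first order condition}
We use Lemma 2.2.3 of \cite{AmbMon}. It says that a smooth embedded path of metrics can be perturbed, by an arbitrarily small amount and among metrics of any fixed finite regularity, into a path $\gamma(t)$ with the following property. For almost every $t$, there are embedded $\gamma(t)$-minimal spheres $\Sigma_j$, of total index at most one, and positive integers $n_j$, such that
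\[
W(S^3,\gamma(t))=\sum n_j\,area(\Sigma_j),\qquad \frac{d}{dt}W(S^3,\gamma(t))=\frac12\sum n_j\int_{\Sigma_j}\tr_{\Sigma_j}\partial_t\gamma\,dA .
\]
The width is a Lipschitz function along such paths.

\begin{lemm}\label{lemm-first}
Let $g$ be a local maximum of the normalised width among all smooth metrics, and let $\Lambda=W(S^3,g)$. There is a probability measure $\nu'$ on $\mathcal{M}_\Lambda$ such that
\[
\int_{\mathcal{M}_\Lambda}\left(\fint_\Sigma\tr_\Sigma h\,dA\right)d\nu'=\frac23\fint_{S^3}\tr h\,dV
\]
for every smooth symmetric two-tensor $h$.
\end{lemm}

\begin{proof}
We adapt the argument given for conformal variations in \cite{AmbMon}, Subsection 5.2. Suppose that $\int\tr h\,dV<0$. For small $t>0$, the metric $g+th$ has smaller volume than $g$, and hence smaller width.

Apply the quoted lemma on shorter and shorter intervals. We find metrics $g_j\to g$, tensors $h_j\to h$, and $g_j$-minimal spheres of index at most one and area at most $W(S^3,g_j)$, on which the tangential trace of $h_j$ has non-positive integral. By Theorem \ref{thm-sharp}, there is $\Sigma\in\mathcal{M}_\Lambda$ with $\int_\Sigma\tr_\Sigma h\,dA\leq0$.

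The same theorem shows that the unit mass varifolds $\Sigma/area(\Sigma)$, with $\Sigma\in\mathcal{M}_\Lambda$, form a compact set. If $\nu'$ did not exist, the Hahn-Banach theorem would give a smooth tensor $h$ and a number $c$ such that
\[
\frac23\fint_{S^3}\tr h\,dV<c<\fint_\Sigma\tr_\Sigma h\,dA\qquad\text{for all }\Sigma\in\mathcal{M}_\Lambda.
\]
The tensor $h-\frac c2g$ would then contradict the previous paragraph.
\end{proof}

\subsection{Proof of Theorem \ref{thm-nomax}}
Suppose that $g$ is a local maximum, and apply Lemma \ref{lemm-first} to the trace-free tensor $h=3Ric-Rg$. By \eqref{eq-gauss},
\[
\int_\Sigma\tr_\Sigma h\,dA=\int_\Sigma\big(R-3Ric(N,N)\big)dA=8\pi-q(\Sigma)+2\int_\Sigma|A|^2dA\geq0 .
\]
Hence $\nu'$ is concentrated on the set $\mathcal{K}$ of totally geodesic spheres in $\mathcal{M}_\Lambda$ with $q=8\pi$. These spheres have index one. Their curvature is bounded, so $\mathcal{K}$ is compact in the smooth topology.

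Taking $h=fg$ in Lemma \ref{lemm-first} shows that the measure
\[
d\nu=\frac{vol(S^3,g)}{area(\Sigma)}\,d\nu'
\]
is equidistributed. By Corollary \ref{cor-geodesic}, $g$ is round. But the round metric is a strict local minimum of the normalised width among Berger metrics (\cite{AmbMon}, Theorem 1.3.2), a contradiction. \qed

\section{Homogeneous metrics near the round one}\label{Sec-6}

Let $g$ be a left-invariant metric close to $g_1$, and write $W=W(S^3,g)$. The equators $\Sigma_n=\{x;\,\langle x,n\rangle=0\}$, $n\in S^3$, are minimal for $g$ (see \cite{Amb}, Section 2), and they have area $W$ (\cite{AmbMon}, Subsection 4.3). Left translations permute them transitively, so
\begin{equation}\label{eq-crofton}
\fint_{S^3}\left(\int_{\Sigma_n}f\,dA\right)dn=W\fint_{S^3}f\,dV\qquad\text{for all }f\in C^0(S^3).
\end{equation}

\subsection{A quadratic form}
Let $P_n$ be the six-dimensional space of restrictions to $\Sigma_n$ of quadratic forms of $\mathbb{R}^4$. It contains the constants. The \textit{graph} of $\varphi\in P_n$ is the image of $x\mapsto \cos\varphi(x)\,x+\sin\varphi(x)\,n$. The normal velocity of the corresponding variation is $\psi=g(n,N)\varphi$.

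Let $\mathcal{Q}_n(\varphi)$ be the second variation of the $g$-area. For $g$ near $g_1$, it is non-degenerate on $P_n$, and $\mathcal{Q}_n(1)<0$. Given a smooth function $w$ on $S^3$, define
\[
L_n(\varphi)=2\int_{\Sigma_n}\psi\,\partial_Nw\,dA .
\]
Let $G_n(w)$ be the critical value of $L_n+\frac12\mathcal{Q}_n$ on $P_n$, and let $G(w)=\fint G_n(w)\,dn$.

Choose bases of the spaces $P_n$ by left translation. The components of $L_n$ are then sums of integrals $\int_{\Sigma_n}a(n,x)\,Xw$ with respect to the round area, where $X$ is a smooth vector field and the smooth weight $a$ depends smoothly on $g$. The Funk transform on $S^3$ has eigenvalues $O(1/\ell)$ in degree $\ell$, so it maps $H^{-1}$ to $L^2$. Expanding $a$ in spherical harmonics in $n$, we get
\begin{equation}\label{eq-bounded}
\fint_{S^3}|L_n|^2dn\leq C\fint_{S^3}w^2dV .
\end{equation}
The same estimate shows that $G$ is a bounded quadratic form on $L^2$ that depends continuously on $g$ in norm.

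\begin{lemm}\label{lemm-gap}
If $g$ is close enough to $g_1$ and is not round, there is $c>0$ such that $G(w)\leq(W-c)\fint w^2dV$ for every $w$ of zero average.
\end{lemm}

\begin{proof}
The form $G$ is invariant under left translations. So spherical harmonics of different degrees are $G$-orthogonal, and we may treat degree one separately from the rest.

\smallskip
\textit{Degrees at least two.} By continuity, it suffices to show that $G\leq0$ on these degrees when $g=g_1$. In this case $G_n=\|m_0\|^2-\frac12\|m_2\|^2$, where $m_j$ is the component of degree $j$ of $\partial_Nw$ on $\Sigma_n$.

By Schur's lemma, the value of $G(w)/\fint w^2$ in degree $\ell$ is the mean of $G_n$, for one fixed $n$, over an orthonormal basis of that degree. Let $\kappa=\ell+1$, and let $\theta$ be the distance to $n$. Such a basis consists of the $\kappa^2$ functions $u_j(\theta)Y_{jm}/\sin\theta$, where $0\leq j\leq\ell$, the $Y_{jm}$ are spherical harmonics on $S^2$ of mean square one, and
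\[
u_0=\sin\kappa\theta,\qquad u_j=(\kappa^2-j^2)^{-1/2}(u_{j-1}'-j\cot\theta\,u_{j-1}).
\]
If $\ell$ is even, then $u_0'$ and $u_2'$ vanish at $\pi/2$, and $G=0$. If $\ell\geq 3$ is odd, then $u_0'(\pi/2)^2=\kappa^2$ and $u_2'(\pi/2)^2=\kappa^2(\kappa^2-4)/(\kappa^2-1)$. Hence
\[
\frac{G(w)}{\fint w^2}=4\pi\left(1-\frac52\,\frac{\kappa^2-4}{\kappa^2-1}\right)\leq-4\pi .
\]

\smallskip
\textit{Degree one.} Let $w=\langle x,e\rangle$ with $|e|=1$, so that $\fint w^2=1/4$. The number $\mathcal{D}(g)=W-4G(w)$ does not depend on $e$, by invariance. It is multiplied by a positive factor when $g$ is scaled.

After scaling, $g=\exp(h)$ for a trace-free symmetric $3\times3$ matrix $h$. Then $\mathcal{D}$ is a smooth $SO(3)$-invariant function of $h$, so
\[
\mathcal{D}=\mathcal{D}(g_1)+c_0|h|^2+O(|h|^3).
\]
It remains to show that $\mathcal{D}(g_1)=0$ and $c_0>0$. This can be read off from the Berger metrics
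\[
g=g_1+k\,\xi^\flat\otimes\xi^\flat,\qquad \xi(x)=xi,\qquad \rho^2=1+k.
\]

On $\Sigma_n$, put $z=\langle\xi,n\rangle=\cos\theta$ and $S=(\rho^2-kz^2)^{1/2}$, and let $\phi$ be the longitude. The induced metric is $d\theta^2+S^2\sin^2\theta\,d\phi^2$, and $\psi=\rho\varphi/S$. In particular,
\begin{equation}\label{eq-berger}
W=2\pi\int_{-1}^1S\,dz=4\pi\left(1+\frac k3-\frac{k^2}{15}\right)+O(k^3).
\end{equation}
The height $Z=z/S$ and the longitude $\phi$ identify $\Sigma_n$ conformally with the round $S^2$. Linear functions $\varphi$ give variations through equators, and the corresponding Jacobi functions $\psi$ are the linear functions of $S^2$. Therefore (\textit{cf}.\ \cite{TorUrb})
\[
\mathcal{Q}_n=\int_{S^2}\left(|\nabla\psi|^2-2\psi^2\right).
\]

Write $e=e_1n+e_2\,ni+e_\perp$, with $e_\perp$ orthogonal to $n$ and $ni$. For a suitable origin of $\phi$,
\[
\partial_Nw\,dA=\rho\Big[e_1+(\rho^{-2}-1)\big(e_1z^2+|e_\perp|z\sqrt{1-z^2}\cos\phi\big)\Big]dz\,d\phi=m\,dZ\,d\phi ,
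\]
where
\[
m=e_1\rho^2(1+kZ^2)^{-5/2}-k|e_\perp|\big(1+O(k)\big)Z\sqrt{1-Z^2}\cos\phi .
\]
The function $m$ is even. Its components $m_j$ on $S^2$ satisfy
\[
\|m_0\|^2=4\pi e_1^2\,\frac{(3+2k)^2}{9(1+k)},\qquad \|m_2\|^2=4\pi k^2\left(\frac59e_1^2+\frac1{15}|e_\perp|^2\right)+O(k^3),
\]
and the remaining ones are $O(k^2)$.

Among all even functions, the critical value of $L_n+\frac12\mathcal{Q}_n$ is thus $\|m_0\|^2-\frac12\|m_2\|^2+O(k^4)$. The critical point $\varphi=S\psi/\rho$ lies within $O(k^2)$ of $P_n$, so restricting to $P_n$ changes this value by $O(k^4)$. The averages of $e_1^2$ and $|e_\perp|^2$ over $n$ are $1/4$ and $1/2$. Hence
\[
4G(w)=4\pi\left(1+\frac k3+\frac{k^2}9-\frac{5k^2}{18}-\frac{k^2}{15}\right)+O(k^3).
\]
Comparing with \eqref{eq-berger}, we find $\mathcal{D}=\frac{2\pi}3k^2+O(k^3)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm-homogeneous}}
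Consider the metric $e^{2w}g$, with $\eta=\|w\|_{C^2}$ small. By scaling, we may assume that $w$ has zero average. By Taylor's formula, the area of the graph of a small $\varphi\in P_n$ in this metric is
\[
\int_{\Sigma_n}e^{2w}dA+L_n(\varphi)+\tfrac12\mathcal{Q}_n(\varphi)+O\big(\eta|\varphi|\,\|w\|_{L^2(\Sigma_n)}+\eta|\varphi|^2+|\varphi|^3\big).
\]
Let $\varphi_n$ be the critical point of $L_n+\frac12\mathcal{Q}_n$, so that $|\varphi_n|\leq C|L_n|\leq C\eta$. At $\varphi_n+t$, this quadratic function equals $G_n(w)+\frac12\mathcal{Q}_n(1)t^2$. Since $\mathcal{Q}_n(1)<0$, there is a universal $\delta>0$ such that the graphs of $\varphi_n+t$, $|t|\leq\delta$, have area at most
\begin{equation}\label{eq-sweep}
\int_{\Sigma_n}e^{2w}dA+G_n(w)+C\eta\big(|L_n|^2+\|w\|^2_{L^2(\Sigma_n)}\big).
\end{equation}

Choose a cut-off function $\zeta$, supported in $(-1,1)$ and equal to one on $[-\delta,\delta]$. The graphs of $t+\zeta(t)\varphi_n$, $|t|\leq\pi/2$, form a sweep-out. Its leaves with $|t|\geq\delta$ are close to round spheres of area at most $4\pi\cos^2\delta$. If $g$ is close to $g_1$ and $\eta$ is small, they are smaller than the central leaf. So \eqref{eq-sweep} is an upper bound for $W(S^3,e^{2w}g)$, for every $n$.

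We average over $n$, and use \eqref{eq-crofton}, \eqref{eq-bounded} and Lemma \ref{lemm-gap}:
\begin{align*}
W(S^3,e^{2w}g)&\leq W\fint e^{2w}dV+(W-c+C\eta)\fint w^2dV\\
&\leq W\left(\fint e^{3w}dV\right)^{2/3}-(c-C'\eta)\fint w^2dV .
\end{align*}
The second line holds because $(\fint e^{3w})^{2/3}-\fint e^{2w}=(1+O(\eta))\fint w^2$. For small $\eta$, this is the assertion of the theorem. \qed

\section*{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}
\setcounter{subsection}{0}

\subsection{Compactness in analytic metrics}
We first state the case of Sharp's theorem \cite{Sha} that is recorded in \cite{AmbMon}, Theorem A.1.

\begin{thm}\label{thm-sharp}
Let $g_j\to g$ in $C^3$, and let $\Sigma_j$ be embedded minimal two-spheres in $(S^3,g_j)$ of bounded area and index at most one. A subsequence converges as varifolds to $m\Sigma$, where $\Sigma$ is an embedded minimal two-sphere of index at most one and $m\in\{1,2\}$. If $m=1$, the convergence is graphical, and it is smooth when $g_j=g$. If $m=2$, then $\Sigma$ has a positive Jacobi function. If all the $\Sigma_j$ are stable, then $m=1$ and $\Sigma$ is stable.
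\end{thm}

\begin{thm}\label{thm-compact}
If $g$ is real-analytic, then $\mathcal{M}_\Lambda$ is compact and contains finitely many stable spheres.
\end{thm}

\begin{proof}
Let $S$ be a stable sphere with a non-zero Jacobi function. We may take this function to be positive, and it spans the kernel. The local family $S_t$ of $S$ then foliates a neighbourhood of $S$. The mean curvature of $S_t$ is an analytic function $h(t)=O(t^2)$ times a positive function.

\smallskip
\textit{Stable spheres are isolated.} A stable sphere is non-isolated among minimal spheres exactly when it is degenerate and $h\equiv0$. In that case all the $S_t$ are non-isolated stable spheres of the same area. So the non-isolated stable spheres form a one-manifold, on which the area is locally constant. By Theorem \ref{thm-sharp}, each of its components is compact, and hence is a circle.

Go twice around such a circle, following one side of the sphere. The volume of this side changes in a strictly monotone way, because the velocity is a Jacobi function without zeros. This is absurd. So stable spheres are isolated, and by Theorem \ref{thm-sharp} finitely many of them have area at most $\Lambda$.

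\smallskip
\textit{Multiplicity two does not occur.} Suppose that $\Sigma_j\to2S$. By the above, $0$ is an isolated zero of the function $h$ of $S$. Regard $t$ as a function near $S$, and put
\[
\mathbf{n}=\frac{\nabla t}{|\nabla t|},\qquad X=\frac{\nabla t}{|\nabla t|^2},\qquad \Sigma=\Sigma_j,\qquad \tau=\max_\Sigma|t|.
\]
By the monotonicity formula, $0<\tau\to0$. We take $h$ to have the sign of $\dv\mathbf{n}$. The maximum principle gives $h(\max_\Sigma t)\leq0\leq h(\min_\Sigma t)$. Hence the interval $t(\Sigma)$ contains $0$, and its length is at least $\tau$.

In coordinates adapted to the gradient lines of $t$, we have $X=\partial_t$, and $g$ has no mixed terms. The same is then true of the Lie derivative $\mathcal{L}_Xg$. Writing $\mathbf{n}^T$ for the component of $\mathbf{n}$ tangent to $\Sigma$, we obtain
\[
\dv_\Sigma X=O(|h|+|\mathbf{n}^T|^2).
\]
Now $\dv_\Sigma(tX)=|\mathbf{n}^T|^2+t\dv_\Sigma X$ has zero integral over $\Sigma$, and $\Delta_\Sigma t=\dv_\Sigma(|\nabla t|^2X)$. For small $\tau$, it follows that
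\begin{equation}\label{eq-energy}
\int_\Sigma|\nabla^\Sigma t|^2dA\leq C\tau^3\qquad\text{and}\qquad\int_\Sigma|\Delta_\Sigma t|^2dA\leq C\tau^3 .
\end{equation}

We claim that there is a point $p$ such that $|A|\leq C/dist(\cdot,p)$ on $\Sigma$. The sphere $\Sigma$ is unstable, by Theorem \ref{thm-sharp}. Let $r_0>0$ be the infimum of the radii of the balls in which it is unstable, and choose $p$ so that it is unstable in $B(p,2r_0)$. For $x\in\Sigma$ and $r=dist(x,p)$, the ball $B(x,r/4)$ either has radius less than $r_0$ or is disjoint from $B(p,2r_0)$. As the index is one, $\Sigma$ is stable in this ball in both cases. The claim follows from Schoen's estimate \cite{Sch}.

By the claim and the monotonicity formula, $\Sigma\cap\{r\leq dist(\cdot,p)\leq2r\}$ is covered by a bounded number of discs of radius $cr$, whose doubles are graphs with uniformly bounded geometry after rescaling. By \eqref{eq-energy} and the interior $W^{2,2}$ estimate, the oscillation of $t$ on each of these discs is at most $C\tau^{3/2}$. We need $O(\log(1/\tau))$ discs to cover $\Sigma\setminus B(p,\tau^2)$, and the oscillation of $t$ on $\Sigma\cap B(p,\tau^2)$ is at most $C\tau^2$. So
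\[
\tau\leq length(t(\Sigma))\leq C\tau^{3/2}\log(1/\tau),
\]
which fails for small $\tau$.
\end{proof}

\subsection{An elementary inequality}

\begin{lemm}\label{lemm-elementary}
Let $a\geq0$ be a smooth function supported in $(-1,1)$. For all $|b|\leq1$ and $\varepsilon>0$,
\[
\int_{\mathbb{R}}a(\xi)\,\frac{\xi^2+b}{(\xi^2+b)^2+\varepsilon^2}\,d\xi\geq-2\sup|a''|-\log 3\cdot\sup a .
\]
\end{lemm}

\begin{proof}
We may assume that $a$ is even. We may also assume that $b=-\xi_0^2<0$, for otherwise the integrand is non-negative. The kernel is the real part of $(\xi^2+\lambda)^{-1}$, where $\lambda=b+i\varepsilon$, and its absolute value is at most $|\xi^2-\xi_0^2|^{-1}$. Since $a'(0)=0$,
\[
|a(\xi)-a(\xi_0)|\leq\tfrac12\sup|a''|\,|\xi^2-\xi_0^2|.
\]
Replacing $a$ by the constant $a(\xi_0)\geq0$ on $[-2,2]$ thus changes the integral by at most $2\sup|a''|$. Finally,
\[
\mathrm{Re}\int_{-2}^2\frac{d\xi}{\xi^2+\lambda}\geq\mathrm{Re}\,\frac{\pi}{\sqrt\lambda}-\int_{|\xi|>2}\frac{d\xi}{\xi^2-1}\geq-\log3,
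\]
because the principal square root of $\lambda$ has positive real part.
\end{proof}

\end{document}
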